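# The higher homology of the first Grigorchuk group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homology groups of the first Grigorchuk group $G$ in all degrees, with coefficients in any field. With integer coefficients, we prove that for $n\ge 2$ the group $H_n(G)$ is a direct sum of cyclic $2$-groups of finitely many different orders, each occurring infinitely often. We bound these orders and show that in degree $3$ they are $2$, $4$ and $8$. We also identify the mod $2$ cohomology ring of $G$ with a completion of the continuous cohomology ring of its profinite completion. As applications, every subgroup of $G$ is rationally acyclic, and Grigorchuk's finitely presented amenable group is not of type $FP_3$.

## 1. Introduction

The first Grigorchuk group $G$ is a group of automorphisms of the rooted binary tree, generated by four involutions. The generator $a$ exchanges the two maximal subtrees. The other three preserve both subtrees and act on them according to the recursion
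$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b). \tag{1.1}$$
This group is an infinite torsion group and was the first known group of intermediate growth. The reader will find a full introduction in de la Harpe's book [12, Chapter VIII] and in the survey [2].

We study the homology of $G$ in degrees above two. The low degrees have received much attention. Starting from Lysenok's presentation [16], Grigorchuk [9] proved that $H_2(G)$ is an elementary abelian $2$-group of infinite rank. Bartholdi and Siegenthaler [3] analyzed such Schur multipliers as modules over a polynomial ring. Benli [4] proved that the profinite completion $\widehat G$ has infinite-dimensional $H^2(\widehat G;\mathbb F_2)$. Recently, Anjos Teixeira and Kochloukova [1] proved that $H_2(G)$ is detected by finite quotients, with integer or finite cyclic coefficients.

Miller and Steinberg [17] computed the homology of the groupoid associated with $G$ in all degrees. They point out that little is known about the higher homology of $G$ itself, or about the $K$-theory of its $C^*$-algebra. We know of no earlier computation of $H_n(G)$ for any $n\ge3$, even with rational coefficients.

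The recursion (1.1) embeds $G$ in $G\wr C_2$. It yields an operator $\tau$ on homology: transfer to the stabilizer of a subtree, then project onto that subtree. This operator is central in [17], and a degree-two version is used in [3]. In the opposite direction, $G$ contains $K\wr C_2$ for a subgroup $K$ of finite index, so homology classes of $K$ can be multiplied and squared inside $G$.

Our main results are Theorems 5.1 and 5.2. The first gives, for each $n\ge2$, a finite nonempty set $J_n$ of positive integers such that
$$H_n(G)\cong\bigoplus_{j\in J_n}(\mathbb Z/2^j)^{(\infty)}.$$
Here $(\infty)$ denotes a countably infinite direct sum. This determines the homology of $G$ over every field. We prove that $J_3=\{1,2,3\}$ and that $|J_n|$ has order of magnitude $\log n$. For $n\ge4$ we bound $J_n$ from both sides, but we do not determine it exactly. The second theorem compares $G$ with $\widehat G$ and extends the mod $2$ results of [1] and [4] to all degrees.

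The proofs rest on three ingredients. First, we compare two descriptions of $G$ as a semidirect product with a dihedral group. Modulo a finite summand, $\tau$ turns out to be a shift. Its kernel is described by a dihedral group and the tensor square of a chain complex.

Second, we transfer classes to $K\times K$. This bounds the torsion in degree $n$ by the torsion in degrees at most $n/2$. Products and Pontryagin squares give bounds in the other direction.

Third, we approximate $G$ by groups that are virtually products of free groups. The first approximation splits off equivariantly at the level of mod $2$ chains, and tensor powers carry this splitting to all the others.

Section 2 introduces the operators, and Section 3 reviews the approximating groups and the homology of wreath products. Section 4 contains the chain level decompositions. In Section 5 we state the main theorems and derive their consequences for subgroups and $K$-theory. The torsion estimates occupy Section 6, and the main theorems are proved in Section 7. Section 8 treats Grigorchuk's finitely presented HNN extension of $G$.

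## 2. Transfer and substitution operators on the homology of $G$

We first fix notation. Homology has integer coefficients unless others are shown, and $g^h=h^{-1}gh$. Let $W_k$ be the automorphism group of the rooted binary tree of height $k$. We write $L\wr W_k=L^{2^k}\rtimes W_k$, so that $W_1=C_2$ and $L\wr W_{k+l}=(L\wr W_l)\wr W_k$. We regard $G$ as a subgroup of $G\wr C_2$ by (1.1), and hence of every $G\wr W_k$.

Let $S=G\cap(G\times G)$. This subgroup has index two and comes with two projections $\pi_0,\pi_1\colon S\to G$. Put
$$V=\{1,b,c,d\},\qquad D=\langle a,d\rangle,\qquad \Delta=\langle a,c\rangle .$$
Let $B$ and $K$ be the normal closures in $G$ of $b$ and $(ab)^2$, respectively. We use the following standard facts.

**Proposition 2.1** ([12, Chapter VIII], [2])**.**

1. *Every element of $G$ has order a power of $2$. The group $V$ is a Klein four-group, and $D$ and $\Delta$ are dihedral of orders $8$ and $16$. The elements $a,b,d$ give a basis of $H_1(G)\cong(\mathbb Z/2)^3$.*
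2. *We have $G=B\rtimes D$, $B=K\rtimes\langle b\rangle$ and $G/K\cong D\times C_2$.*
3. *We have $B\times B\le G$, and $K\times K$ is a subgroup of index $4$ in $K$. Hence $K_k=K^{2^k}\le G\wr W_k$ is a normal subgroup of finite index in $G$.*
4. *Every subgroup of finite index in $G$ contains some $K_k$.*
5. *The recursion (1.1) defines a homomorphism $\langle a\rangle*V\to(\langle a\rangle*V)\wr C_2$. Every element of the kernel of $\langle a\rangle*V\to G$ is killed by some iterate of it.*

We put $Q_k=G/K_k$ and $Q=Q_0$. Thus $Q_k\le Q\wr W_k$ and $\widehat G=\varprojlim Q_k$.

Let $\theta\colon G\to D$ be the retraction with kernel $B$, followed by the automorphism of $D$ that exchanges $a$ and $d$. The homomorphism $\sigma(g)=(\theta(g),g)$ satisfies
$$\sigma(a)=aca,\qquad\sigma(b)=d,\qquad\sigma(c)=b,\qquad\sigma(d)=c.$$
It therefore maps $G$ injectively into $S$; it is Lysenok's substitution [16]. Note that $\sigma(K)=1\times K\le K$, and that $\pi_0$ and $\pi_1$ are surjective.

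**Lemma 2.2.** *We have $G=(B\times B)\rtimes\Delta$. The subgroup $\Delta_0=\Delta\cap S$ equals $\sigma(D)$, and each $\pi_i$ maps it isomorphically onto $D$.*

*Proof.* The subgroup $B\times B$ is normal and contains $d$. Since $b=cd$, we get $G=(B\times B)\Delta$. Moreover, $\Delta\cap S=\langle c,aca\rangle=\sigma(D)$. This meets $B\times B$ trivially because $D\cap B=1$. The last assertion follows from the formula for $\sigma$. ∎

For a subgroup $L'\le L$ of finite index, let $\operatorname{tr}^L_{L'}\colon H_n(L)\to H_n(L')$ be the transfer. We recall three properties [6, III.9].

- **(T1)** The transfer followed by the inclusion is multiplication by $[L:L']$.
- **(T2)** If the image of $\varphi\colon L_1\to L$ is transitive on $L/L'$, then $\operatorname{tr}^L_{L'}\varphi_*=\varphi_*\operatorname{tr}^{L_1}_{\varphi^{-1}(L')}$.
- **(T3)** If $L'$ is normal, the inclusion followed by the transfer is the sum of the conjugations by the elements of $L/L'$.

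**Definition 2.3.** Let $n\ge1$. We put $\tau=(\pi_1)_*\operatorname{tr}^G_S\colon H_n(G)\to H_n(G)$. We let $F_n\subseteq H_n(G)$ be the sum of the images of $H_n(D)$ and $H_n(V)$, and we put $A_n=H_n(G)/F_n$.

Conjugation by $a$ exchanges $\pi_0$ and $\pi_1$. Hence, for a homomorphism $\varphi=(\varphi_0,\varphi_1)\colon L\to S\le G$, property (T3) gives
$$\tau\varphi_*=(\varphi_0)_*+(\varphi_1)_*. \tag{2.1}$$

**Lemma 2.4.** *We have $\tau(F_n)\subseteq F_n$, and $\tau\sigma_*x\equiv x \pmod{F_n}$ for every $x\in H_n(G)$.*

*Proof.* The subgroup $V$ lies in $S$, and its two projections are $\langle a\rangle$ and $V$. By (2.1), $\tau$ sends the image of $H_n(V)$ into $F_n$. By (T2), it sends the image of $H_n(D)$ into the image of the homology of $\pi_1(D\cap S)=\langle b\rangle$. Finally, $\tau\sigma_*=\theta_*+\mathrm{id}$ by (2.1), and $\theta$ takes values in $D$. ∎

We denote by $\bar\tau$ the induced endomorphism of $A_n$, and we put
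$$Y_n=\ker(\bar\tau\colon A_n\to A_n).$$

## 3. Review of finitely presented covers and of the homology of wreath products

### 3.1 Covers of $G$

The approximation of a contracting group by iterating the recursion on a finitely presented cover is well known; see [5] and [3, Section 3]. We need the following version.

Let $\Gamma=D*_{\langle d\rangle}V$, which surjects onto $G$. The recursion (1.1) defines a homomorphism $\Gamma\to\Gamma\wr C_2$, because the images of $a$ and $d$ generate the dihedral group $\langle b\rangle\wr C_2$ of order $8$. Let $G_k$ be the preimage of $G$ under $\Gamma\wr W_k\to G\wr W_k$, and let $p_k\colon G_k\to G$ be the projection. Then $G_0=\Gamma$ and $G_k\le G_{k-1}\wr C_2$. Applying the recursion in each coordinate gives homomorphisms $G_k\to G_{k+1}$ over $G$.

**Lemma 3.1.** *We have $G=\varinjlim G_k$. The kernel $\widetilde K$ of $\Gamma\to Q$ is free of rank $3$.*

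*Proof.* Each $p_k$ is surjective, with kernel $(\ker p_0)^{2^k}$. By Proposition 2.1(5), every element of this kernel dies in some $G_l$.

The groups $D$ and $V$ inject into $Q$, which has order $16$. Thus $\widetilde K$ acts freely on the Bass–Serre tree of $\Gamma$. The quotient graph has $2+4$ vertices and $8$ edges. ∎

The next statement says that the eventual behavior of $\tau$ can be read on a virtually free cover. The same principle underlies the groupoid computation in [17].

**Proposition 3.2.** *Every element of $A_n$ is killed by a power of $\bar\tau$.*

*Proof.* On $p_k^{-1}(S)\le G_{k-1}\times G_{k-1}$, the homomorphism $\pi_1p_k$ factors through $p_{k-1}$. By (T2), $\tau$ sends the image of $(p_k)_*$ into the image of $(p_{k-1})_*$. These images exhaust $H_n(G)$ by Lemma 3.1.

Since $\langle d\rangle$ is a retract of $V$, the Mayer–Vietoris sequence shows that $H_n(D)\oplus H_n(V)\to H_n(\Gamma)$ is surjective. So the image of $(p_0)_*$ is $F_n$. ∎

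### 3.2 Wreath products

We describe the homology of wreath products by tensor powers of chain complexes, a method that goes back to Nakaoka [18]. For a complex $M$ of $\Pi$-modules, $H_*(\Pi;M)$ denotes hyperhomology. It is invariant under equivariant quasi-isomorphisms, and it satisfies Shapiro's lemma and (T1); see [6, Chapter VII].

Let $C_*(L)$ be the normalized bar complex of a group $L$. It is the cellular chain complex of the standard classifying space, and it splits naturally as $\mathbb Z\oplus\bar C_*(L)$. If $\Pi$ acts on $L$ by automorphisms, the Borel construction gives
$$H_*(L\rtimes\Pi)=H_*(\Pi;C_*(L)). \tag{3.1}$$
Similarly, if $\Pi$ acts on $L\times L$ through $\operatorname{Aut}(L)\wr C_2$, then
$$H_*((L\times L)\rtimes\Pi)=H_*(\Pi;C_*(L)\otimes C_*(L)). \tag{3.2}$$
The exchange of the two factors carries the Koszul sign. Both identifications are natural and commute with transfers to subgroups of $\Pi$.

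We also need a version for extensions that do not split. Let $E\to Q$ be a surjection with kernel $L$, and let $E[k]$ be the preimage of $Q_k$ in $E\wr W_k$. For example,
$$\Gamma[k]=G_k,\qquad G[k]=G,\qquad Q_2[k]=Q_{k+2},\qquad Q[k]=Q_k. \tag{3.3}$$
Let $\mathcal F(E)$ be the homogeneous standard resolution of $\mathbb F_2$ over $\mathbb F_2E$. Its complex of $L$-coinvariants, denoted $R(E)$, is a complex of $\mathbb F_2Q$-modules with homology $H_*(L;\mathbb F_2)$.

**Lemma 3.3.** *There is an isomorphism $H_*(E[k];\mathbb F_2)\cong H_*(Q_k;R(E)^{\otimes 2^k})$, natural for homomorphisms over $Q$.*

*Proof.* The group $E[k]$ is an extension with kernel $L^{2^k}$ and quotient $Q_k$. It permutes the standard basis of $\mathcal F(Q_k)\otimes\mathcal F(E)^{\otimes2^k}$ freely, so this complex is a free resolution of $\mathbb F_2$. Take coinvariants first under $L^{2^k}$ and then under $Q_k$. ∎

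### 3.3 The special cases of dihedral groups and Moore complexes

Let $m\ge2$ be a power of two. In degree $n\ge1$, the homology of the dihedral group of order $2m$ is [11]
$$\begin{cases}(\mathbb Z/2)^{n/2}& \text{if } n\text{ is even},\\ (\mathbb Z/2)^{(n+3)/2}& \text{if } n\equiv1\pmod 4,\\ (\mathbb Z/2)^{(n+1)/2}\oplus\mathbb Z/m& \text{if } n\equiv3\pmod4.\end{cases} \tag{3.4}$$

Put $P=\bar C_*(C_2)$ and $X_n=H_n(C_2;P\otimes P)$, where $C_2$ exchanges the factors. The homology of $P$ is $\mathbb Z/2$ in each positive odd degree and zero otherwise. Since $D\cong C_2\wr C_2$, formula (3.2) gives
$$H_n(D)\cong H_n(C_2)^2\oplus X_n\qquad(n\ge1). \tag{3.5}$$
In particular, $X_2\cong\mathbb Z/2$ and $X_3\cong\mathbb Z/4$.

Let $M(n,q)$ be the Moore complex with a generator $x$ in degree $n$, a generator $y$ in degree $n+1$, and $\partial y=qx$. The following calculation is the classical Pontryagin square.

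**Lemma 3.4.** *If $n$ is odd and $q$ is even, then $H_{2n+1}(C_2;M(n,q)^{\otimes2})\cong\mathbb Z/2q$.*

*Proof.* Use the periodic resolution for $C_2=\langle t\rangle$, with $\partial e_1=(t-1)e_0$ and $\partial e_2=(t+1)e_1$. We omit tensor signs. We have $t(xx)=-xx$ and $t(xy)=yx$.

The chains of degree $2n+1$ have basis $u=e_0xy$, $v=e_0yx$ and $w=e_1xx$. The boundaries are generated by $v-u+qw$ and $q(u+v)$. Use the first relation to eliminate $v$. Since $\partial u=-q\,e_0xx$ and $\partial w=-2\,e_0xx$, the remaining cycles are the multiples of $z=u-\frac q2w$. The second relation becomes $2qz=0$. ∎

## 4. Chain level decompositions

We now compute $H_*(G)$ in two ways, from $G=B\rtimes D$ and from $G=(B\times B)\rtimes\Delta$. The first shows that $\bar\tau$ is a shift, and the second describes its kernel.

### 4.1 The subgroup $B$

Let $\chi\colon G\to C_2$ be the homomorphism that kills $a$ and $d$ and is nontrivial on $b$ and $c$. Since $d$ commutes with $b$, the conjugates of $b$ under $D$ are
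$$b_1=b=(a,c),\quad b_2=b^a=(c,a),\quad b_3=b^{ad}=(c,a^b),\quad b_4=b^{ada}=(a^b,c).$$

**Lemma 4.1.** *The elements $b_1,\dots,b_4$ give a basis of $H_1(B)\cong(\mathbb Z/2)^4$. The homomorphism $B\to H_1(B)$ kills $K_2$.*

*Proof.* The subgroup generated by the $b_i$ is normalized by $D$ and by $b$, so it equals $B$. Hence $H_1(B)$ is a quotient of $(\mathbb Z/2)^4$.

Let $\kappa\colon G\le G\wr C_2\to C_2\wr C_2$ be induced by $\chi$. It kills $c$ and $K_1$. The elements $u=\kappa(a)$ and $u'=\kappa(a^b)$ are distinct commuting involutions. The homomorphism $(\kappa\pi_0,\kappa\pi_1)$ sends $b_1,\dots,b_4$ to
$$(u,1),\quad(1,u),\quad(1,u'),\quad(u',1).$$
These form a basis of an elementary abelian group of rank four. So this homomorphism is the abelianization of $B$, and it kills $K_1\times K_1=K_2$. ∎

Let $P'=\bigoplus_i\bar C_*(\langle b_i\rangle)\subseteq\bar C_*(B)$. As a complex of $D$-modules, $P'$ is induced from the complex $P$ with trivial action of $\langle d\rangle$.

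**Proposition 4.2.** *There is a $D$-equivariant decomposition $\bar C_*(B)=P'\oplus N$ with $H_0(N)=H_1(N)=0$. For $n\ge1$,*
$$H_n(G)=F_n\oplus H_n(D;N),\qquad F_n=H_n(D)\oplus H_n(D;P').$$
*The group $F_n$ is the sum of a finite elementary abelian $2$-group and, when $n\equiv3\pmod4$, one copy of $\mathbb Z/4$.*

*Proof.* By Lemma 4.1, there are homomorphisms $\beta_i\colon B\to\langle b_i\rangle$ that fix $b_i$ and kill the other three generators. The group $D$ permutes them as it permutes the $b_i$. Thus $\sum_i(\beta_i)_*$ is an equivariant retraction of $\bar C_*(B)$ onto $P'$. Let $N$ be its kernel. The retraction is an isomorphism on $H_1$, so $H_1(N)=0$.

Formula (3.1) gives $H_n(G)=H_n(D)\oplus H_n(D;P')\oplus H_n(D;N)$. For $V=\langle b\rangle\times\langle d\rangle$ it gives $H_n(V)=H_n(\langle d\rangle)\oplus H_n(\langle d\rangle;P)$. The first summand of $H_n(V)$ maps into $H_n(D)$. By Shapiro's lemma, the second maps isomorphically onto $H_n(D;P')$. This identifies $F_n$, and its structure follows from (3.4). ∎

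Let $s\colon A_n\to A_n$ be the following map: lift to the summand $H_n(D;N)$, apply $\sigma_*$, and project to $A_n$.

**Corollary 4.3.** *We have $\bar\tau s=\mathrm{id}$ and $A_n=\bigoplus_{k\ge0}s^kY_n$. Consequently,*
$$H_n(G)\cong F_n\oplus Y_n^{(\infty)}.$$

*Proof.* Lemma 2.4 gives $\bar\tau s=\mathrm{id}$, so $1-s\bar\tau$ is a projection onto $Y_n$. By Proposition 3.2, each $x\in A_n$ is the finite sum
$$x=\sum_{k\ge0}s^k(1-s\bar\tau)\bar\tau^kx.$$
If $\sum_{k\le l}s^ky_k=0$ with $y_k\in Y_n$, applying $\bar\tau^l$ gives $y_l=0$. So the sum is direct. ∎

### 4.2 The kernel of $\bar\tau$

Put $T_n=H_n(\Delta;\bar C_*(B)\otimes\bar C_*(B))$.

**Proposition 4.4.** *For $n\ge1$, we have $Y_n\oplus F_n\cong H_n(\Delta)\oplus H_n(D;P')\oplus T_n$.*

*Proof.* Write $\bar C=\bar C_*(B)$. By Lemma 2.2 and (3.2),
$$H_n(G)=H_n(\Delta)\oplus H_n\big(\Delta;(\bar C\otimes\mathbb Z)\oplus(\mathbb Z\otimes\bar C)\big)\oplus T_n .$$
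In these terms, $\tau$ is the transfer from $\Delta$ to $\Delta_0$, followed by a map to $H_n(D;C_*(B))$. The latter map is induced by the isomorphism $\pi_1\colon\Delta_0\to D$ and the augmentation of the first tensor factor.

Therefore $\tau$ sends $H_n(\Delta)$ into $H_n(D)$ and kills $T_n$. The coefficients of the middle summand are induced from the $\Delta_0$-complex $\mathbb Z\otimes\bar C$. On that summand, $\tau$ is the Shapiro isomorphism onto
$$H_n(D;\bar C)=H_n(D;P')\oplus H_n(D;N).$$
Hence $\tau^{-1}(F_n)\cong H_n(\Delta)\oplus H_n(D;P')\oplus T_n$. On the other hand, $\tau^{-1}(F_n)$ contains $F_n$ as a direct summand, with quotient $Y_n$. ∎

**Proposition 4.5.** *There is an isomorphism*
$$T_n\cong X_n^2\oplus I_n\oplus H_n(\Delta;N\otimes N),\qquad I_n=\bigoplus_{i\ge1\text{ odd}}H_{n-i}(\langle a\rangle;N/2N).$$
*The inclusion of the direct summand $X_n^2$ in $H_n(G)$ factors through $H_n(B\wr\langle a\rangle)$.*

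*Proof.* We expand $(P'\oplus N)^{\otimes2}$.

The group $\Delta$ permutes the sixteen summands $\bar C_*(\langle b_i\rangle)\otimes\bar C_*(\langle b_j\rangle)$ of $P'\otimes P'$. Suppose that a nontrivial element $(\theta(\delta),\delta)$ of $\Delta_0$ preserves one of them. Then both $\delta$ and $\theta(\delta)$ are conjugate to $d$ in $D$. This is impossible, because $\theta$ exchanges the distinct conjugacy classes of $a$ and $d$. So $\Delta_0$, which has order $8$, permutes the summands freely.

The element $a$ preserves the summand with $i=j=1$, so $\Delta$ is not transitive. Hence there are two $\Delta$-orbits, each with stabilizers of order two. Every involution in $\Delta\setminus\Delta_0$ is conjugate to $a$ in $\Delta$. Thus each orbit contains a summand whose stabilizer is $\langle a\rangle$, and $a$ acts on it by exchanging the two factors. Shapiro's lemma gives $H_n(\Delta;P'\otimes P')\cong X_n^2$, together with the stated factorization.

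The complex $(P'\otimes N)\oplus(N\otimes P')$ is induced from the $\Delta_0$-complex $P'\otimes N$. This in turn is induced from $\bar C_*(\langle b\rangle)\otimes N$, whose stabilizer is generated by $(d,a)$. Its contribution is therefore $H_n(\langle a\rangle;P\otimes N)$, with trivial action on $P$. The complex $P$ is homotopy equivalent to $\bigoplus_{i\text{ odd}}M(i,2)$. Since $N$ is torsion-free, $M(i,2)\otimes N$ is equivariantly quasi-isomorphic to $N/2N$ shifted by $i$. This gives $I_n$. ∎

## 5. The homology of $G$

We state here the two main theorems. Their proofs are deferred to Section 7, since the first depends on the estimates of Section 6.

### 5.1 Integer and field coefficients

**Theorem 5.1.** *For every $n\ge2$ there is a finite set $J_n$ of positive integers such that*
$$H_n(G)\cong\bigoplus_{j\in J_n}(\mathbb Z/2^j)^{(\infty)}.$$
*These sets have the following properties.*

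1. *$J_2=\{1\}$ and $J_3=\{1,2,3\}$.*
2. *Every $J_n$ contains $1$. If $n\equiv3\pmod4$, then $J_n$ also contains $2$ and $3$.*
3. *If $(2^j-1)m\le n\le2^jm-1$ for some integer $m\ge1$, then $j\in J_n$. This holds in particular if $2^j$ divides $n+1$, or if $(2^j-1)^2\le n$.*
4. *If $j\in J_n$, then $2^j\le32\,n^{11}$.*

The case $n=2$ is Grigorchuk's theorem [9]. Parts 3 and 4 give
$$\lfloor\tfrac12\log_2n\rfloor\le|J_n|\le11\log_2n+5.$$

### 5.2 Comparison between $G$, its covers and its profinite completion

The homology and cohomology of $\widehat G$ are the continuous ones.

**Theorem 5.2.** *For every $k\ge0$, the following statements hold.*

1. *The composite $H_*(G_k;\mathbb F_2)\to H_*(G;\mathbb F_2)\to H_*(Q_{k+2};\mathbb F_2)$ is injective.*
2. *The groups $H_*(G;\mathbb F_2)$ and $H_*(Q_{k+2};\mathbb F_2)$ have the same image in $H_*(Q_k;\mathbb F_2)$.*

*Consequently, both maps*
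$$H_*(G;\mathbb F_2)\to H_*(\widehat G;\mathbb F_2),\qquad H^*(\widehat G;\mathbb F_2)\to H^*(G;\mathbb F_2)$$
*are injective. The ring $H^*(G;\mathbb F_2)$ is the degreewise completion of $H^*(\widehat G;\mathbb F_2)$ with respect to the kernels of the maps to $H^*(G_k;\mathbb F_2)$.*

### 5.3 Consequences

Theorem 5.1 and the universal coefficient theorem give the homology over every field.

**Corollary 5.3.** *Let $\mathbb F$ be a field. If $\operatorname{char}\mathbb F\ne2$, then $H_n(G;\mathbb F)=0$ for all $n\ge1$. If $\operatorname{char}\mathbb F=2$, then $H_n(G;\mathbb F)$ has dimension $3$ for $n=1$ and countably infinite dimension for every $n\ge2$.*

Together with Theorem 5.2, this shows that $H^n(\widehat G;\mathbb F_2)$ has countably infinite dimension for every $n\ge2$. It is a proper subspace of $H^n(G;\mathbb F_2)$, which is uncountable.

The rational cohomological dimension of $G$ is infinite [7]. Nevertheless, all its subgroups are rationally acyclic.

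**Corollary 5.4.** *For every subgroup $L\le G$ and every $n\ge1$, the group $H_n(L)$ is a $2$-group. It has finite exponent if $L$ is finitely generated.*

*Proof.* Homology commutes with directed unions, so we may assume that $L$ is finitely generated. The claim is clear if $L$ is finite.

Grigorchuk and Wilson [10] proved that every infinite finitely generated subgroup of $G$ is abstractly commensurable with $G$. By Proposition 2.1(4), an infinite $L$ therefore has a subgroup of finite index isomorphic to some $K^{2^k}$. The index is a power of two, because $L$ is a $2$-group. Proposition 6.2 below shows that each $H_i(K)$ with $i\ge1$ is killed by a power of two. The claim follows from the Künneth formula and (T1). ∎

**Corollary 5.5.** *The group $K_1(C^*(G))$ is torsion. The vector space $K_0(C^*(G))\otimes\mathbb C$ has a basis indexed by the conjugacy classes of $G$.*

*Proof.* The group $G$ is amenable, so its Baum–Connes assembly map is an isomorphism [13]. The equivariant Chern character [15] then gives
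$$K_i(C^*(G))\otimes\mathbb C\cong\bigoplus_{[g]}\ \bigoplus_{n\equiv i\ (2)}H_n(Z_G(g);\mathbb C).$$
Here $Z_G(g)$ is the centralizer, and $[g]$ runs over the conjugacy classes of elements of finite order. Every element of $G$ has finite order, and by Corollary 5.4 only the terms with $n=0$ survive. ∎

## 6. Transfer to branching subgroups and orders of torsion

### 6.1 The upper bound

For a normal subgroup $L$ of $G$ that contains $K$, put
$$L^\sharp=\pi_0(L\cap S)=\pi_1(L\cap S).$$
This is again a normal subgroup containing $K$. Let $U_n(L)\subseteq H_n(K)$ be the image of $\operatorname{tr}^L_K$.

**Lemma 6.1.** *Let $n\ge1$. Suppose that an integer $e$ kills $U_n(L^\sharp)$ and kills $H_i(K)$ for $1\le i\le n/2$. Then $4e$ kills $U_n(L)$.*

*Proof.* Let $y\in U_n(L)$. By transitivity of the transfer, $y=\operatorname{tr}^{L\cap S}_Kx$ for some $x\in H_n(L\cap S)$. Put $z=\operatorname{tr}^K_{K\times K}y$. By (T1), it suffices to show that $ez=0$. We use the decomposition
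$$H_n(K\times K)=H_n(K)\oplus H_n(K)\oplus H_n(\bar C_*(K)^{\otimes2}).$$

By the split Künneth sequence, the last term is a sum of tensor and torsion products. Each involves some $H_i(K)$ with $1\le i\le n/2$, so it is killed by $e$.

The first two components of $z$ are $(\pi_i)_*z$ for $i=0,1$. Put $L_i=L\cap\pi_i^{-1}(K)$. By (T1) and (T2),
$$(\pi_i)_*z=[L_i:K\times K]\,(\pi_i)_*\operatorname{tr}^{L\cap S}_{L_i}x=[L_i:K\times K]\,\operatorname{tr}^{L^\sharp}_K(\pi_i)_*x.$$
This element lies in $U_n(L^\sharp)$, so it is killed by $e$. ∎

**Proposition 6.2.** *Let $n\ge1$ and $\ell=\lfloor\log_2n\rfloor$. Then $2^{11\ell+5}$ kills $H_n(G)$, and $2^{11\ell+11}$ kills $H_n(K)$.*

*Proof.* We argue by induction on $n$. The inductive hypothesis shows that $e=2^{11\ell}$ kills $H_i(K)$ for $1\le i\le n/2$. For $n=1$ this condition is empty.

By (T1), $2e$ kills $H_i(B)$ in the same range. By the Künneth formula, it also kills $H_n(\bar C_*(B)^{\otimes2})$. The transfer from $\Delta$ to the trivial group then shows that $32e$ kills $T_n$. By Proposition 4.4 and (3.4), $32e$ kills $Y_n\oplus F_n$. By Corollary 4.3, it kills $H_n(G)$.

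Next we apply the operation $\sharp$ three times to $K$.

- Since $(ab)^2=(ca,ac)$, the group $K^\sharp$ contains $ac$.
- Since $(ac)^2=(da,ad)$, the group $K^{\sharp\sharp}$ contains $ac$ and $ad$. Hence it contains $b=cd$.
- Since $b=(a,c)$, the group $K^{\sharp\sharp\sharp}$ contains $a$ and $c$, as well as $K^{\sharp\sharp}$. Hence it equals $G$.

As $32e$ kills $U_n(G)$, three applications of Lemma 6.1 show that $4^3\cdot32e$ kills $U_n(K)=H_n(K)$. ∎

### 6.2 Products and squares

Classes of $K$ can be multiplied in $K\wr\langle a\rangle$. To iterate this construction, we must move the result back into $K$.

Let $G^+=\ker\chi$, the normal closure of $a$ and $d$. The group $B\times B$ is generated by conjugates of $d$, because $(1,b^g)=d^{\sigma(g)}$. Hence $B\wr\langle a\rangle\le G^+$. Below we use the same symbol for a homology class of a subgroup and for its images in $H_n(G)$ and $A_n$.

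**Lemma 6.3.** *There is a homomorphism $\zeta\colon G^+\to K$ such that $\bar\tau^4\zeta_*x=x$ in $A_n$ for all $x\in H_n(G^+)$.*

*Proof.* Both $\sigma^2(a)=b^{aca}$ and $\sigma^2(d)=b$ lie in $B$, so $\sigma^2(G^+)\le B$. Let $\beta\colon B\to\langle b\rangle$ be the retraction with kernel $K$. Define $\eta\colon B\to B\times B$ by $\eta(g)=(\beta(g),g)$, and put $\zeta=\sigma\eta\sigma^2$.

We have $\sigma\eta(K)\le K$. Moreover, $\eta(b)=(b,b)=(ad)^2$, so $\sigma\eta(b)=(ac)^4$. This lies in $K$ because $Q$ has exponent four. Thus $\zeta$ takes values in $K$.

By (2.1), $\tau\eta_*$ is congruent modulo $F_n$ to the map induced by the inclusion of $B$. Together with Lemma 2.4, this proves the formula. ∎

**Definition 6.4.** Let $q\ge4$ be a power of two. We say that a subgroup $L\le G$ *carries $(\mathbb Z/q)^t$ in degree $n$* if there is a homomorphism $(\mathbb Z/q)^t\to H_n(L)$ whose composite to $H_n(G)$ is split injective. We say that $n\ge1$ is *$q$-admissible* if $K$ carries $(\mathbb Z/q)^t$ in degree $n$ for every $t$.

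**Lemma 6.5.** *If $G^+$ carries $(\mathbb Z/q)^2$ in degree $n$, then $n$ is $q$-admissible.*

*Proof.* Let $f\colon H_n(G)\to(\mathbb Z/q)^2$ be a left inverse of the given injection. Since $q\ge4$, elements of order two in $(\mathbb Z/q)^2$ vanish modulo $2$. By Proposition 4.2, the reduction of $f(F_n)$ modulo $2$ has dimension at most one.

Choose a surjection $\lambda\colon(\mathbb Z/q)^2\to\mathbb Z/q$ that takes even values on $f(F_n)$. Choose $x\in H_n(G^+)$ with $qx=0$ and $\lambda f(x)=1$. The restriction of $\lambda f$ to the complement $H_n(D;N)$ of $F_n$ defines $f'\colon A_n\to\mathbb Z/q$, and $f'(x)$ is odd.

Put $y=\zeta_*x\in H_n(K)$ and $g=f'\bar\tau^4$. Then $qy=0$, and $g(y)$ is odd by Lemma 6.3. By Proposition 3.2, there is $r\ge1$ with $\bar\tau^ry=0$. For $0\le i<t$, put
$$y_i=\sigma_*^{ir}y\in H_n(K),\qquad g_i=g\bar\tau^{ir}.$$
Lemma 2.4 gives $g_i(y_i)=g(y)$, and $g_l(y_i)=0$ for $l>i$. Thus the matrix $(g_l(y_i))$ is invertible over $\mathbb Z/q$, and the $y_i$ define the required homomorphism. ∎

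**Proposition 6.6.** *The following statements hold.*

1. *The integer $3$ is $4$-admissible.*
2. *If $n$ and $n'$ are $q$-admissible, then so are $n+n'$ and $n+n'+1$.*
3. *If $n$ is odd and $q$-admissible, then $2n+1$ is $2q$-admissible.*

*Proof.* By Proposition 4.5, $B\wr\langle a\rangle$ carries $X_3^2\cong(\mathbb Z/4)^2$ in degree $3$. Lemma 6.5 gives part 1.

For parts 2 and 3, put $M=M(n,q)\oplus M(n,q)\oplus M(n',q)$, taking $n'=n$ in part 3. Every homomorphism between the homology groups of two complexes of free abelian groups is induced by a chain map. By admissibility, there are therefore chain maps
$$M\to C_*(K)\to C_*(G)\to M$$
whose composite is a quasi-isomorphism; the middle map is the inclusion.

The inclusions $K\wr\langle a\rangle\le G\le G\wr C_2$ and formula (3.2) give maps
$$H_*(C_2;M^{\otimes2})\to H_*(K\wr\langle a\rangle)\to H_*(G)\to H_*(G\wr C_2)\to H_*(C_2;M^{\otimes2}).$$
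Their composite is induced by the tensor square of that quasi-isomorphism, so it is an isomorphism. Hence $H_*(C_2;M^{\otimes2})$ is a direct summand of $H_*(G)$, by a map that factors through $H_*(G^+)$.

Expanding $M^{\otimes2}$, we find among its contributions two copies of $H_*(M(n,q)\otimes M(n',q))$. Each is $\mathbb Z/q$ in degrees $n+n'$ and $n+n'+1$. We also find two copies of $H_*(C_2;M(n,q)^{\otimes2})$. For odd $n$, each is $\mathbb Z/2q$ in degree $2n+1$, by Lemma 3.4. Lemma 6.5 now gives parts 2 and 3. ∎

## 7. Proof of the main theorems

*Proof of Theorem 5.1.* By Proposition 6.2, $H_n(G)$ is a countable abelian $2$-group of exponent at most $32n^{11}$. An abelian group of finite exponent is a direct sum of cyclic groups of prime power order, with uniquely determined multiplicities [14]. In particular, finite summands can be cancelled from isomorphisms between such groups. Propositions 4.2, 4.4 and 4.5, together with (3.5), therefore give
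$$Y_n\oplus H_n(C_2)^2\cong H_n(\Delta)\oplus X_n\oplus I_n\oplus H_n(\Delta;N\otimes N). \tag{7.1}$$

The homology of $N$ vanishes below degree two. Thus $I_2=0$, and the last term of (7.1) vanishes for $n\le3$. Using (3.4), we obtain
$$Y_2\cong(\mathbb Z/2)^2,\qquad Y_3\cong\mathbb Z/8\oplus\mathbb Z/4\oplus I_3. \tag{7.2}$$

We claim that the elementary abelian group $I_n$ is infinite for every $n\ge3$. Put $Z=H_2(\langle a\rangle;N)$, the group of $\langle a\rangle$-coinvariants of $H_2(N)$. It surjects onto
$$H_2(N)_D=H_2(D;N)\cong A_2\cong Y_2^{(\infty)}.$$
It is also a quotient of $H_2(B)$, so it is killed by a power of two, by Proposition 6.2 and (T1). Hence both $Z/2Z$ and the subgroup $Z[2]$ of elements killed by $2$ are infinite.

By the universal coefficient theorem, $H_2(\langle a\rangle;N/2N)\cong Z/2Z$, and $H_3(\langle a\rangle;N/2N)$ surjects onto $Z[2]$. For each $n\ge3$, one of these two homology groups is a summand of $I_n$. This proves the claim.

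Let $J_n$ be the set of $j\ge1$ for which $Y_n$ has a summand $\mathbb Z/2^j$. The claim and (7.2) give part 1, and show that $1\in J_n$ for all $n\ge2$. If $n\equiv3\pmod4$, then $X_n$ has a summand $\mathbb Z/4$ and $H_n(\Delta)$ has a summand $\mathbb Z/8$. Thus (7.1) gives part 2.

By part 2 and Proposition 4.2, every cyclic summand of $F_n$ also occurs in $Y_n$. Corollary 4.3 now gives
$$H_n(G)\cong F_n\oplus Y_n^{(\infty)}\cong\bigoplus_{j\in J_n}(\mathbb Z/2^j)^{(\infty)}.$$
The exponent bound gives part 4 and the finiteness of $J_n$.

For part 3, we may assume that $q=2^j\ge4$. By parts 1 and 3 of Proposition 6.6, the integer $q-1$ is $q$-admissible. Apply part 2 of that proposition repeatedly with $n'=q-1$. By induction on $m$, every integer between $(q-1)m$ and $qm-1$ is $q$-admissible.

If $q$ divides $n+1$, take $m=(n+1)/q$. If $n\ge(q-1)^2$, take $m=\lfloor n/(q-1)\rfloor$. Then $m\ge q-1$, so $n\le(q-1)m+q-2\le qm-1$. ∎

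*Proof of Theorem 5.2.* In this proof all coefficients are in $\mathbb F_2$. Let $R'$ be the truncation of $R(Q_2)$ in degree one. Thus $R'_0=R(Q_2)_0$, $R'_1=R(Q_2)_1/\partial R(Q_2)_2$, and the higher terms vanish. We claim that the composite
$$R(\Gamma)\to R(G)\to R(Q_2)\to R'$$
is a quasi-isomorphism of complexes of $\mathbb F_2Q$-modules.

By Lemma 3.1, both ends have homology only in degrees zero and one. The map is an isomorphism in degree zero. In degree one it is the surjection $H_1(\widetilde K)\to H_1(K/K_2)$, whose source has dimension three. By Lemma 4.1, the group $K/K_2$ maps onto a subgroup of index at most two in $(\mathbb Z/2)^4$. So the target has dimension at least three, and the claim follows.

Take $2^k$-th tensor powers and apply $H_*(Q_k;-)$. By Lemma 3.3 and (3.3), we obtain maps
$$H_*(G_k)\to H_*(G)\to H_*(Q_{k+2})\to H_*(Q_k;(R')^{\otimes2^k})$$
whose composite is an isomorphism. This proves part 1.

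The map $H_*(Q_{k+2})\to H_*(Q_k)$ is induced by the augmentation $R(Q_2)\to\mathbb F_2$, which factors through $R'$. It therefore factors through $H_*(Q_k;(R')^{\otimes2^k})$. Since $H_*(G)$ surjects onto this group, part 2 follows.

Every class in $H_*(G)$ comes from some $G_k$. If it is nonzero, part 1 shows that it survives in $Q_{k+2}$. Hence $H_*(G)$ injects into $H_*(\widehat G)=\varprojlim H_*(Q_k)$.

By the dual of part 2, a class in $H^*(Q_k)$ that vanishes on $G$ already vanishes on $Q_{k+2}$. Hence $H^*(\widehat G)=\varinjlim H^*(Q_k)$ injects into $H^*(G)$.

By the dual of part 1, $H^*(\widehat G)$ surjects onto each $H^*(G_k)$. Since $H^n(G)=\varprojlim H^n(G_k)$ by Lemma 3.1, the statement about the completion follows. ∎

## 8. Grigorchuk's finitely presented amenable group

Grigorchuk [8] showed that the ascending HNN extension
$$\widetilde G=\langle G,t\mid t^{-1}gt=\sigma(g)\text{ for all }g\in G\rangle$$
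is finitely presented and amenable, but not elementary amenable. It was the first group known to have these three properties. Our description of $H_*(G)$ determines its finiteness type.

**Theorem 8.1.** *For every $n\ge3$, the group $H_n(\widetilde G)$ is not finitely generated. In particular, $\widetilde G$ is finitely presented but not of type $FP_3$.*

*Proof.* The Mayer–Vietoris sequence of the HNN extension embeds the cokernel of $1-\sigma_*\colon H_n(G)\to H_n(G)$ in $H_n(\widetilde G)$. So it suffices to show that this cokernel is not finitely generated.

Using Corollary 4.3, define a surjection $\Lambda\colon H_n(G)\to Y_n$ by projecting to $A_n$ and then sending $\sum_ks^ky_k$ to $\sum_ky_k$. By the definition of $s$, the map $\Lambda(1-\sigma_*)$ vanishes on $H_n(D;N)$. Its image is therefore the finite group $\Lambda(1-\sigma_*)F_n$.

Thus the cokernel surjects onto the quotient of $Y_n$ by a finite subgroup. For $n\ge3$, we proved in Section 7 that $Y_n$ is infinite and has finite exponent. Such a quotient is not finitely generated. ∎

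## References

[1] A. Anjos Teixeira and D. H. Kochloukova. On the residual finiteness of the non-abelian exterior square of wreath products and the Grigorchuk group. arXiv:2610.10417, 2026.

[2] L. Bartholdi, R. I. Grigorchuk and Z. Šunić. Branch groups. In *Handbook of Algebra*, vol. 3, 989–1112. North-Holland, 2003.

[3] L. Bartholdi and O. Siegenthaler. The twisted twin of the Grigorchuk group. *Internat. J. Algebra Comput.* 20 (2010), 465–488.

[4] M. G. Benli. Profinite completion of Grigorchuk's group is not finitely presented. *Internat. J. Algebra Comput.* 22 (2012). arXiv:1011.3880.

[5] M. G. Benli, R. Grigorchuk and P. de la Harpe. Amenable groups without finitely presented amenable covers. *Bull. Math. Sci.* 3 (2013), 73–131.

[6] K. S. Brown. *Cohomology of Groups*. Graduate Texts in Mathematics 87. Springer, 1982.

[7] G. Gandini. Cohomological invariants and the classifying space for proper actions. *Groups Geom. Dyn.* 6 (2012), 659–675.

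[8] R. I. Grigorchuk. An example of a finitely presented amenable group not belonging to the class EG. *Sb. Math.* 189 (1998), 75–95.

[9] R. I. Grigorchuk. On the system of defining relations and the Schur multiplier of periodic groups generated by finite automata. In *Groups St Andrews 1997 in Bath, I*, 290–317. Cambridge University Press, 1999.

[10] R. I. Grigorchuk and J. S. Wilson. A structural property concerning abstract commensurability of subgroups. *J. London Math. Soc.* 68 (2003), 671–682.

[11] D. Handel. On products in the cohomology of the dihedral groups. *Tôhoku Math. J.* 45 (1993), 13–42.

[12] P. de la Harpe. *Topics in Geometric Group Theory*. University of Chicago Press, 2000.

[13] N. Higson and G. Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. *Invent. Math.* 144 (2001), 23–74.

[14] I. Kaplansky. *Infinite Abelian Groups*. University of Michigan Press, 1954.

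[15] W. Lück. Chern characters for proper equivariant homology theories and applications to $K$- and $L$-theory. *J. Reine Angew. Math.* 543 (2002), 193–234.

[16] I. G. Lysenok. A set of defining relations for the Grigorchuk group. *Mat. Zametki* 38 (1985), 503–516.

[17] A. Miller and B. Steinberg. Homology and K-theory for self-similar actions of groups and groupoids. arXiv:2409.02359, 2024.

[18] M. Nakaoka. Homology of the infinite symmetric group. *Ann. of Math.* 73 (1961), 229–257.
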